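# Foliations with numerically trivial canonical class in arbitrary codimension: structure and abundance

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe canonical foliations with numerically trivial canonical class on projective klt varieties in every codimension, extending the codimension one theorems of Loray–Pereira–Touzet, Druel and Druel–Ou. We also prove abundance in numerical dimension zero for log canonical foliated pairs of any rank on any normal projective variety. Both results come from an interpolation theorem along transcendental leaves.

## 1. Introduction

We work over $\mathbb C$. A foliation on a normal variety $X$ is a saturated subsheaf $\mathcal F\subset T_X$ closed under the Lie bracket, and $\mathcal O_X(-K_{\mathcal F})=\det\mathcal F$. It is *canonical* if $K_{\mathcal F}$ is $\mathbb Q$-Cartier and all its discrepancies are nonnegative. Let $\Delta\ge0$ be a $\mathbb Q$-divisor with $K_{\mathcal F}+\Delta$ $\mathbb Q$-Cartier. The pair $(\mathcal F,\Delta)$ is *log canonical* (lc) if invariant prime divisors on or over $X$ have discrepancy $\ge0$ and all others have discrepancy $\ge-1$. We write $\kappa_\sigma$ for Nakayama's numerical dimension. A vector bundle is *numerically flat* if it and its dual are nef.

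Call $x\in X$ *transcendental* for $\mathcal F$ if $X$ is smooth at $x$, $\mathcal F$ is a subbundle at $x$, and no positive-dimensional algebraic subvariety through $x$ is generically tangent to $\mathcal F$. The foliation is *purely transcendental* if a very general point is transcendental.

### Previous results

Let $\mathcal F$ be a canonical foliation of **codimension one** with $K_{\mathcal F}\equiv0$ on a projective klt variety $X$. Then $X$ has a quasi-étale cover $Y\times Z$, with $K_Y\sim0$, on which $\mathcal F$ is the pull-back of a foliation $\mathcal H$ on $Z$ such that:

> $(*)$ Either $Z$ is a curve and $\mathcal H=0$, or $\mathcal H$ is a trivial bundle, $Z$ is an equivariant compactification of a commutative algebraic group, and $\mathcal H$ is induced by a Lie subgroup.

This is due to Touzet [To] for regular foliations, to Loray–Pereira–Touzet [LPT] for smooth $X$, to Druel [D1, Theorem 1.1] for canonical $X$ with $K_{\mathcal F}\sim_{\mathbb Q}0$, and to Druel–Ou [DO] in general.

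In higher codimension, structure results were known under additional hypotheses. They cover algebraically integrable foliations [D1], and regular foliations that have rank two or numerically flat tangent bundle [PT, DPPT]. See also [D3, HP].

The implication $K_{\mathcal F}+\Delta\equiv0\Rightarrow K_{\mathcal F}+\Delta\sim_{\mathbb Q}0$ was known in these cases:

- canonical foliations of codimension one on klt varieties [DO];
- foliations on non-uniruled manifolds [LPT], and the regular foliations treated in [DPPT];
- lc pairs of rank one on $\mathbb Q$-factorial klt varieties [CS2];
- lc pairs in dimension at most three [CS1, LLM];
- algebraically integrable lc pairs [DLM, CHLX].

### New results

**Theorem A (structure).** *Let $X$ be a projective klt variety and $\mathcal F$ a canonical foliation of any codimension with $K_{\mathcal F}\equiv0$. There is a quasi-étale cover $Y\times Z\to X$, with $Y,Z$ klt and $K_Y\sim0$, on which $\mathcal F$ is the pull-back of a purely transcendental foliation $\mathcal H$ on $Z$ with the following properties.*

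1. *$\mathcal H$ is a numerically flat vector bundle, and $K_{\mathcal H}\sim0$.*
2. *The Zariski closure of a very general leaf of $\mathcal H$ has a resolution with a finite étale cover $W$ of the following form. A dense Zariski open set $W^\circ\subset W$ is a principal $G$-bundle over a connected commutative algebraic group $Q$, where $G$ is a connected commutative linear algebraic group acting on $W$. The induced foliation $\mathcal H_W$ is $G$-invariant and is an extension*
$$0\to\mathfrak h_0\otimes\mathcal O_W\to\mathcal H_W\to\mathfrak a\otimes\mathcal O_W\to0 .$$
*Here $\mathfrak h_0\subset\operatorname{Lie}G$ and $\mathfrak a\subset\operatorname{Lie}Q$ generate Zariski dense subgroups. The two maps are induced by the action of $G$ and by $W^\circ\to Q$.*

In codimension two the extension need not split on any cover (Example 6.1). So the literal analogue of $(*)$ is false, and the two-step structure is necessary.

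**Theorem B (abundance).** *Let $(\mathcal F,\Delta)$ be an lc foliated pair of any rank on a normal projective variety. If $\kappa_\sigma(K_{\mathcal F}+\Delta)=0$, then $\kappa(K_{\mathcal F}+\Delta)=0$. In particular, $K_{\mathcal F}+\Delta\equiv0$ implies $K_{\mathcal F}+\Delta\sim_{\mathbb Q}0$.*

**Corollary C.** *In the situation of Theorem A:*

1. *If $\mathcal F$ has codimension one, the cover can be chosen so that $(*)$ holds.*
2. *If $X$ is smooth and $\mathcal F$ is regular, the cover is étale and $\mathcal H$ is hermitian flat.*
3. *If $X$ is smooth and rationally connected, $\mathcal F$ is a trivial bundle generated by commuting vector fields.*

Part (1) shows that Theorem A contains the codimension one classification. Part (2) extends [DPPT, Theorem 1.2] from rank two to every rank.

### Method

Sections vanishing to high order along a non-algebraic leaf are the basis of the algebraicity criteria of Bost [Bo] and Bogomolov–McQuillan [BM]. We iterate their dimension count. The result is that, at a transcendental point, every $N$-jet along the leaf is realized by a polynomial of degree $O(N^{1-\varepsilon})$. The heights of the resulting Wronskians give Theorem B. A weighted Wronskian gives Theorem A(1). Part (2) then follows from Yamanoi's theorem on entire curves and a study of the Albanese map.

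## 2. Interpolation along a leaf

Let $\mathcal F$ have rank $r\ge1$ on a normal projective variety $X$, and let $x$ be a transcendental point. Choose a smooth affine neighbourhood $U$ of $x$ and generators $x_1,\dots,x_n$ of $\mathcal O(U)$ vanishing at $x$, such that $dx_1,\dots,dx_r$ give a basis of $\mathcal F^*|_U$. The dual basis $D_1,\dots,D_r$ consists of commuting derivations, and
$$D_jx_i=g_{ij}(x_1,\dots,x_n)\tag{2.1}$$
for some polynomials $g_{ij}$. Fix an effective ample Cartier divisor $A$ with $x\notin A$ and $\operatorname{div}(x_i)+A\ge0$ for all $i$. Polynomials of degree $\le d$ in the $x_i$ are then sections of $\mathcal O_X(dA)$.

Let $R=\mathbb C[[x_1,\dots,x_r]]$ be the completed local ring of the leaf at $x$, with maximal ideal $\mathfrak m$. Let $P_d\subset R$ be the image of the polynomials of degree $\le d$ in $x_1,\dots,x_n$. For an ideal $I\subset R$ put
$$\delta_I(N)=\min\{d:\ R=P_d+I+\mathfrak m^N\},\qquad \delta(N)=\delta_{(0)}(N)\le N.$$

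**Theorem 2.1.** *There is $\varepsilon>0$ such that $\delta(N)=O(N^{1-\varepsilon})$.*

*Proof.* We use two facts.

(a) *If $\mathfrak p\subset R$ is prime and $e=\dim R/\mathfrak p\ge1$, then some $e+1$ of the $x_i$ are algebraically independent modulo $\mathfrak p$.*

Indeed, the kernel of $\mathcal O(U)\to R/\mathfrak p$ defines an irreducible subvariety $S\ni x$, and $R/\mathfrak p$ is a quotient of $\widehat{\mathcal O}_{S,x}$. Thus $\dim S\ge e$. If equality held, a branch of $S$ at $x$ would lie in the leaf, and $S$ would be tangent to $\mathcal F$.

(b) *There is an integer $\gamma$ such that, if $d\ge2$ and $f_1,\dots,f_r\in P_d$ generate an ideal of finite colength, then this colength is at most $d^\gamma$.*

By (2.1), the $x_i$ form a Noetherian chain on the leaf. So (b) is the Gabrielov–Khovanskii bound [GK] for the multiplicity of an isolated common zero of Noetherian functions.

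Fix an integer $M\ge2$. Put $d_0=2$ and $d_j=(r+1)!\,M^rd_{j-1}^{\gamma}$. We construct $f_1,\dots,f_r\in\mathfrak m$ such that, with $I_j=(f_1,\dots,f_j)$,
$$f_j\in P_{d_j}\cap(I_{j-1}+\mathfrak m^{Md_j}),\qquad \dim R/I_j=r-j.$$

Suppose $I=I_{j-1}$ is constructed, and put $e=r-j+1$. For general linear forms $u_1,\dots,u_e$ in $x_1,\dots,x_r$, the ideal $I+(u)$ has finite colength, which is at most $d_{j-1}^\gamma$ by (b). Hence
$$\dim_{\mathbb C}R/(I+\mathfrak m^k)\le\dim_{\mathbb C}R/(I+(u)^k)\le d_{j-1}^\gamma k^e.$$
Every minimal prime $\mathfrak p$ of $I$ has $\dim R/\mathfrak p=e$. By (a), $P_{d_j}$ has a subspace meeting $\mathfrak p$ trivially whose dimension is
$$\binom{d_j+e+1}{e+1}>\frac{d_j^{e+1}}{(e+1)!}\ge d_{j-1}^\gamma(Md_j)^e.$$
So $P_{d_j}\cap(I+\mathfrak m^{Md_j})$ is not contained in $\mathfrak p$. A general element $f_j$ of this space avoids all minimal primes of $I$, as required.

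Next,
$$\delta_{I_{j-1}}(N)\le N/M+\delta_{I_j}(N).\tag{2.2}$$
To see this, work modulo $I_{j-1}+\mathfrak m^N$. Any $h\in R$ is congruent to $q_0+f_jh_1$ with $q_0\in P_{\delta_{I_j}(N)}$. Repeat with $h_1$, and so on. Since $f_j^a\equiv0$ once $aMd_j\ge N$, we get $h\equiv\sum_{a<N/(Md_j)}f_j^aq_a$. This proves (2.2).

Finally, $\delta_{I_r}(N)\le d_r^\gamma\le M^c$ with $c$ independent of $M$ and $N$. Therefore $\delta(N)\le rN/M+M^c$. Take $M=\lceil N^{1/(c+1)}\rceil$. ∎

Let $X^\circ$ be the open set where $X$ is smooth and $\mathcal F$ is a subbundle. Its complement has codimension at least two. The $k$-jets along the leaves of sections of $\mathcal O(dA)$ form an algebraic vector bundle $J^k(dA)$ on $X^\circ$. It is filtered with quotients $\operatorname{Sym}^i\mathcal F^*\otimes\mathcal O(dA)$ for $0\le i\le k$.

For $N\ge2$ we put
$$\rho=\binom{N+r-1}{r},\qquad \mu=\frac{N-1}{r+1}.$$
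There are $\rho$ multi-indices $\alpha\in\mathbb N^r$ with $|\alpha|<N$, and each coordinate $\alpha_i$ has mean value $\mu$ on this set.

## 3. Abundance

### 3.1 Wronskians

Keep the notation of §2 and assume that $X$ is smooth. Let $K$ be the divisor of the rational section $dx_1\wedge\dots\wedge dx_r$ of $\det\mathcal F^*$. It represents $K_{\mathcal F}$ and is supported outside $U$.

Put $d=\delta(N)$. Choose monomials $p_1,\dots,p_\rho$ of degree $\le d$ that form a basis of $R/\mathfrak m^N$, and set
$$w_N=\det(D^\alpha p_j)_{|\alpha|<N,\ 1\le j\le\rho}\in\mathcal O(U).$$
Then $w_N(x)\ne0$. Up to a constant, $w_N$ represents the wedge product of the jets of the $p_j$. This is a regular section of $\det J^{N-1}(dA)=\mathcal O(\rho\mu K+\rho dA)$ on $X^\circ$. Hence
$$E_N:=\operatorname{div}(w_N)+\rho\mu K+\rho dA\ge0.\tag{3.1}$$
Since $d/\mu\to0$, we recover the following consequence of [CP].

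**Lemma 3.1.** *If a foliation on a projective manifold has a transcendental point, its canonical class is pseudo-effective.*

### 3.2 Divisors of numerical dimension zero

We use these properties of the negative part $N_\sigma(D)$ of a pseudo-effective divisor $D$ on a projective manifold [Na, III.§1, V.§§1–2].

- Every effective divisor numerically equivalent to $D$ is $\ge N_\sigma(D)$. Also $N_\sigma(D+A)\le N_\sigma(D)$ for ample $A$.
- $D-N_\sigma(D)$ lies in the closed movable cone, and $N_\sigma$ vanishes on that cone.
- The components of $N_\sigma(D)$ are numerically independent, and $N_\sigma(B)=B$ for every effective $\mathbb R$-divisor $B$ supported on them.
- $\kappa_\sigma(D)=0$ if and only if $D\equiv N_\sigma(D)$. In that case, if $D$ is a sum of pseudo-effective divisors, each summand has $\kappa_\sigma=0$.

In particular, if $D$ is a $\mathbb Q$-divisor with $\kappa_\sigma(D)=0$, then $N_\sigma(D)$ is a $\mathbb Q$-divisor.

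**Lemma 3.2.** *Let $\Theta=N_\sigma(D)$ and let $A$ be ample. There is an integer $c>0$ such that, for all $s\ge0$, every effective $E\equiv s\Theta+A$ satisfies $E\ge(s-c)\Theta$.*

*Proof.* The divisor $B_s=s\Theta-N_\sigma(s\Theta+A)$ is effective and supported on $\Theta$, and $B_s+A$ lies in the closed movable cone. Suppose the $B_s$ are unbounded. Rescaling and passing to a limit gives a nonzero effective $B$, supported on $\Theta$, in the closed movable cone. Then $B=N_\sigma(B)=0$, a contradiction. So $B_s\le c\Theta$ for some $c$, and $E\ge s\Theta-B_s\ge(s-c)\Theta$. ∎

### 3.3 Heights

Let $k$ be a finite extension of $\mathbb Q(y)$, where $y=(y_1,\dots,y_s)$ are algebraically independent. We use Moriwaki's heights [Mo, §3] for the big polarization given by $\mathcal O(1)$ on $\mathbb P^s_{\mathbb Z}$ with a suitably scaled Fubini–Study metric. For $s=0$ these are the usual heights.

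Let $h\colon\bar k\to\mathbb R_{\ge0}$ be the naive height. Write $\|P\|$ for the sum of the absolute values of the coefficients of an integer polynomial $P$.

**(H1)** *For $0\ne\Phi\in\mathbb Z[y,t]$, the roots $\tau\in\bar k$ of $\Phi$ as a polynomial in $t$, counted with multiplicity, satisfy $\sum h(\tau)=O(\deg\Phi+\log\|\Phi\|)$.*

This is Mahler's inequality. By the product formula, Gauss's lemma and Jensen's formula, $\sum h(\tau)$ is the sum of two terms. The first is the sum of the logarithmic Gauss norms of $\Phi$ at the prime divisors of $\mathbb P^s_{\mathbb Z}$. Only the hyperplane at infinity can contribute positively, and it contributes $O(\deg\Phi)$. The second is the Fubini–Study integral over $y\in\mathbb C^s$ of the logarithmic Mahler measure of $\Phi(y,\cdot)$. The integrand is at most $\log\|\Phi\|+\deg\Phi\cdot\log^+|y|$.

**(H2)** *Let $C$ be a smooth projective curve over $k$, with $x\in C(k)$ and $t\in k(C)$ nonconstant. The Néron–Tate height $\hat h$ of a symmetric ample class is a positive definite quadratic form on $\operatorname{Pic}^0(C)(\bar k)\otimes\mathbb Q$. Away from the poles of $t$, one has $\hat h(P-x)=O(h(t(P))+1)$.*

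The first assertion is [Mo, §3.4]. The second is the usual comparison of heights, since $t^*\mathcal O(1)$ is ample.

### 3.4 The purely transcendental case

**Proposition 3.3.** *Let $\mathcal F$ be a purely transcendental foliation on a projective manifold $X$. If $\kappa_\sigma(K_{\mathcal F})=0$, then $\kappa(K_{\mathcal F})=0$.*

*Proof.* We may assume $r\ge1$. Put $\Theta=N_\sigma(K_{\mathcal F})$, choose a transcendental point $x\notin\operatorname{Supp}\Theta$, and use §3.1. The $\mathbb Q$-divisor $L=K-\Theta$ is numerically trivial, and we must show $L\sim_{\mathbb Q}0$.

Let $C$ be a general complete intersection curve through $x$. By the Lefschetz theorem it suffices to show that the class $\ell$ of $L|_C$ in $\operatorname{Pic}^0(C)\otimes\mathbb Q$ is zero. Choose a nonconstant rational function $t$ on $C$, and a finitely generated field $k$ over which all these data are defined. Every $w_N$ is then defined over $k$. Implied constants below do not depend on $N$.

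*Step 1: a relation in the Jacobian.* Apply Lemma 3.2 to $E_N/(\rho d)$. For large $N$, the divisor $E_N'=E_N-\rho(\mu-cd)\Theta$ satisfies $0\le E_N'\le E_N$, and
$$E_N'=\operatorname{div}(w_N)+\rho\mu L+\rho d(A+c\Theta).$$
None of these divisors passes through $x$, so they restrict to $C$. Write $E_N'|_C=\sum m_PP$ with $m_P\in\mathbb Q_{\ge0}$. Then
$$\sum m_P=O(\rho d),\qquad \sum m_P[P-x]=\rho\mu\,\ell+\rho d\,\ell_0,\tag{3.2}$$
where $\ell_0$ does not depend on $N$.

*Step 2: the size of $w_N$.* Let $b_1,\dots,b_m$ be the functions $x_i$ together with the coefficients of the $g_{ij}$. By (2.1), the $D_j$ lift to derivations of a polynomial ring over $\mathbb Z$ in $m$ variables. Each lift raises the degree of a polynomial $P$ by $O(1)$ and multiplies $\|P\|$ by $O(\deg P)$.

So $D^\alpha p_j$ is an integer polynomial in the $b_i$ of degree $O(N)$ and norm $N^{O(N)}$. Since $\rho\le N^r$, expanding the determinant gives $w_N=\Psi_N(b)$ for an integer polynomial $\Psi_N$ with
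$$e_N:=\deg\Psi_N=O(\rho N),\qquad\log\|\Psi_N\|=O(\rho N\log N).$$

*Step 3: the heights of the zeros.* Let $y$ be a transcendence basis of $k$ and let $\nu=[k(C):\mathbb Q(y,t)]$. Choose $0\ne u\in\mathbb Z[y,t]$ such that every $ub_i|_C$ is integral over $\mathbb Z[y,t]$. Then $g_N=u^{e_N}w_N|_C$ is nonzero and integral. Let $0\ne\Phi_N\in\mathbb Z[y,t]$ be its norm.

The conjugates of the $ub_i|_C$ are roots of fixed monic polynomials over $\mathbb Z[y,t]$. Their values over a point $(y,t)\in\mathbb C^{s+1}$, and the value of $u$, are therefore bounded by $(2+|y|+|t|)^{c_1}$ for a constant $c_1$. Hence
$$|\Phi_N(y,t)|\le\|\Psi_N\|^{\nu}(2+|y|+|t|)^{c_1\nu e_N}.$$
By Cauchy's inequalities, $\deg\Phi_N=O(\rho N)$ and $\log\|\Phi_N\|=O(\rho N\log N)$.

The quotient $\Phi_N/g_N$ is integral over $\mathbb Z[y,t]$, so it is regular on $C$ away from the poles of $t$. Thus for $P$ outside a fixed finite set,
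$$m_P\le\operatorname{ord}_P(w_N|_C)\le\operatorname{ord}_P\Phi_N.$$
Apply (H1) and (H2) to these points, and (3.2) to the fixed finite set. We obtain
$$\sum m_P\,\hat h(P-x)=O(\rho N\log N).\tag{3.3}$$

*Step 4: conclusion.* By (3.2), (3.3), the triangle inequality for $\hat h^{1/2}$ and the Cauchy–Schwarz inequality,
$$\rho\mu\,\hat h(\ell)^{1/2}\le O(\rho d)+\Big(\sum m_P\Big)^{1/2}\Big(\sum m_P\hat h(P-x)\Big)^{1/2}=O\big(\rho\sqrt{dN\log N}\big).$$
Thus $\hat h(\ell)=O(d\log N/N)$. This tends to $0$ by Theorem 2.1, so $\ell=0$. ∎

### 3.5 Proof of Theorem B

By [LPT, §2.3], $\mathcal F$ is the pull-back of a purely transcendental foliation under a dominant rational map with connected fibres. By [ACSS, Theorem 2.2], this map has a birational model $f\colon X'\to T$ that is an equidimensional toroidal morphism. Here $T$ is smooth, $X'$ is $\mathbb Q$-factorial, and there is a birational morphism $\pi\colon X'\to X$. The toroidal boundary contains the $\pi$-exceptional divisors and the strict transform of $\Delta$.

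Write $\mathcal F'=\pi^{-1}\mathcal F=f^{-1}\mathcal H$, and let $\mathcal G$ be the foliation by fibres of $f$. Let $\Delta'$ be the strict transform of $\Delta$ plus the reduced exceptional divisor. By log canonicity, $D=K_{\mathcal F'}+\Delta'$ is the sum of $\pi^*(K_{\mathcal F}+\Delta)$ and an effective exceptional divisor. So $\kappa_\sigma(D)=0$, and it suffices to prove $\kappa(D)\ge0$.

Outside a subset of codimension two there is an exact sequence $0\to\mathcal G\to\mathcal F'\to f^*\mathcal H$. The last map is onto wherever $f$ is smooth. Taking determinants gives
$$D\sim_{\mathbb Q}(K_{\mathcal G}+\Gamma)+f^*K_{\mathcal H}+B,\tag{3.4}$$
where $\Gamma$ is the horizontal part of $\Delta'$ and $B\ge0$ is vertical. The coefficients of $\Gamma$ are at most one, so the toroidal pair $(\mathcal G,\Gamma)$ is lc [ACSS, Lemma 3.1].

We use two known results on algebraically integrable foliations.

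(i) Let $F$ be a general fibre and $\Gamma'\ge0$ a $\mathbb Q$-divisor. If $(F,\Gamma'|_F)$ is lc and $\kappa(K_F+\Gamma'|_F)\ge0$, then $K_{\mathcal G}+\Gamma'$ is pseudo-effective [D2, Proposition 4.1].

(ii) If $\kappa_\sigma(K_{\mathcal G}+\Gamma)=0$, then $\kappa(K_{\mathcal G}+\Gamma)=0$ [CHLX, DLM]. Namely, the minimal model program with scaling of [CHLX] contracts the negative part and yields a numerically trivial lc pair. Its log canonical class is torsion by [DLM, Theorem 1.4].

On a very general fibre, $D|_F=K_F+\Gamma|_F$ is pseudo-effective. Apply (i) to $\Gamma$ plus a small general ample divisor and pass to the limit. This shows that $K_{\mathcal G}+\Gamma$ is pseudo-effective. By Lemma 3.1, so is $K_{\mathcal H}$.

All three summands of (3.4) are therefore pseudo-effective, and so have $\kappa_\sigma=0$. By (ii) and Proposition 3.3, the first two are $\mathbb Q$-linearly equivalent to effective divisors. Hence $\kappa(D)\ge0$. ∎

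## 4. Numerical flatness

Call a reflexive sheaf $\mathcal E$ *weakly positive* if there are positive integers $k_i,e_i$ with $e_i/k_i\to0$ such that $\operatorname{Sym}^{[k_i]}\mathcal E\otimes\mathcal O(e_iA)$ is generically generated by global sections. Here $A$ is ample and the brackets denote the reflexive hull.

**Proposition 4.1.** *Let $\mathcal F$ be a purely transcendental foliation of rank $r\ge1$ on a normal projective variety, with $K_{\mathcal F}$ $\mathbb Q$-Cartier and numerically trivial. Then $\mathcal E=\mathcal F^*$ is weakly positive.*

*Proof.* Use the notation of §2. Let $p\colon\mathbb P\to X^\circ$ be the bundle of lines $l\subset\mathcal F_y$, with tautological sequence
$$0\to\mathcal S\to p^*\mathcal E\to\mathcal O(1)\to0.$$
In the local ring $R_y$ of the leaf at $y$, let $I_l$ be the ideal of functions that vanish at $y$ and whose differential kills $l$. In adapted coordinates, $I_l=(t^2,s_1,\dots,s_{r-1})$. So $I_l^N\supset\mathfrak m_y^{2N}$, and $R_y/I_l^N$ has as a basis the monomials $t^is^\beta$ with $i+2|\beta|<2N$.

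Put $d=\delta(2N)$. The spaces $R_y/I_l^N$, twisted by $\mathcal O(dA)$, form a quotient bundle $\mathcal Q$ of $p^*J^{2N-1}(dA)$. Filter it by order of vanishing and then by degree in $\mathcal S$. The quotients are
$$\mathcal O(i)\otimes\operatorname{Sym}^j\mathcal S\otimes p^*\mathcal O(dA),\qquad i+2j<2N.$$
Write $i=2a$ or $i=2a+1$. Then $(a,\beta)$ runs twice through the $\rho$ multi-indices of length $<N$. So $\mathcal Q$ has rank $2\rho$, the exponents $i$ sum to $4\rho\mu+\rho$, and each coordinate of $\beta$ sums to $2\rho\mu$. Since $\det\mathcal S=p^*\mathcal O(K_{\mathcal F})\otimes\mathcal O(-1)$, we get
$$\det\mathcal Q=\mathcal O(m)\otimes p^*\mathcal O(2\rho\mu K_{\mathcal F}+2\rho dA),\qquad m=\rho(2\mu+1).$$

By the definition of $d$, the sections of $\mathcal O(dA)$ generate $\mathcal Q$ along $p^{-1}(x)$. Their wedge products generate $\det\mathcal Q$ there. Hence the sections of $\operatorname{Sym}^m\mathcal E\otimes\mathcal O(2\rho\mu K_{\mathcal F}+2\rho dA)$ over $X^\circ$ give at $x$ a base point free system $V\subset\operatorname{Sym}^m\mathcal E_x$.

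By the Nullstellensatz there is $k_0$ such that $V^j\cdot\operatorname{Sym}^{k_0}\mathcal E_x=\operatorname{Sym}^{k_0+jm}\mathcal E_x$ for all $j$. Choose $e_0$ with $\operatorname{Sym}^{[k_0]}\mathcal E\otimes\mathcal O(e_0A)$ globally generated. As $K_{\mathcal F}\equiv0$, the divisor $j(A-2\rho\mu K_{\mathcal F})$ is very ample for sufficiently divisible $j$. Multiplying sections and extending them from $X^\circ$ to $X$, we see that
$$\operatorname{Sym}^{[k_0+jm]}\mathcal E\otimes\mathcal O\big((e_0+j(2\rho d+1))A\big)$$
is generated at $x$. As $j\to\infty$, the ratio of the twist to the symmetric degree tends to $(2\rho d+1)/m=O(\delta(2N)/N)$. By Theorem 2.1 this is arbitrarily small. ∎

**Lemma 4.2.** *Let $\mathcal E$ be a weakly positive reflexive sheaf on a projective klt variety $X$ of dimension $n\ge2$, with $\det\mathcal E$ $\mathbb Q$-Cartier and numerically trivial. Its reflexive pull-back to some quasi-étale cover is a numerically flat vector bundle.*

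*Proof.* A weakly positive vector bundle on a projective manifold is nef on every curve through a very general point. If its first Chern class vanishes, it is therefore numerically flat by [HP, Theorem 1.8], and all its Chern classes vanish.

Torsion-free quotients of $\mathcal E$ have nonnegative degree, so $\mathcal E$ is $A$-semistable. A very general complete intersection surface $S$ has quotient singularities. On a finite normal cover $\widehat S\to S$, the reflexive pull-back $\widehat{\mathcal E}$ of $\mathcal E|_S$ is locally free. Its Chern numbers compute the orbifold Chern numbers of $\mathcal E$ (see [LT]).

Sections of twists of $\operatorname{Sym}^{[k]}\mathcal E$ pull back outside a finite subset of $\widehat S$, and extend by normality. So $\widehat{\mathcal E}$ is weakly positive. The first paragraph, applied on a resolution of $\widehat S$, gives $\widehat{\operatorname{ch}}_2(\mathcal E)\cdot A^{n-2}=0$.

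By Lu–Taji [LT, Theorem 1.4], a semistable reflexive sheaf on a projective klt variety with $c_1\cdot A^{n-1}=\widehat{\operatorname{ch}}_2\cdot A^{n-2}=0$ becomes locally free on a quasi-étale cover. The pull-back of $\mathcal E$ to this cover is still weakly positive. The first paragraph, applied on a resolution, shows that it is numerically flat. ∎

**Proof of Theorem A(1).** Druel's splitting theorem [D1, Proposition 8.14] holds in every codimension. It gives a quasi-étale cover $Y\times Z\to X$, with $Y,Z$ klt and $K_Y\sim0$, on which $\mathcal F$ is the pull-back of a purely transcendental canonical foliation $\mathcal H$ on $Z$ with $K_{\mathcal H}\equiv0$.

If $\mathcal H=0$, both parts of Theorem A are trivial. Otherwise, by Proposition 4.1 and Lemma 4.2, $\mathcal H$ becomes numerically flat on a quasi-étale cover of $Z$. Its determinant is torsion by Theorem B, so it is trivial on a further étale cover. ∎

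## 5. Closures of leaves

### 5.1 Three lemmas

The first lemma is an explicit form of a result of Simpson [Si, §3].

Let $W$ be a projective manifold. Consider pairs $(\mathcal U,\eta)$ in which $\mathcal U$ is a hermitian flat bundle with connection $D$, and $\eta$ is an $\operatorname{End}\mathcal U$-valued $(0,1)$-form. We require that $D\eta=0$, that $\eta\wedge\eta=0$, and that $\eta$ strictly lowers a finite filtration by $D$-flat subbundles. Then $\nabla=D+\eta$ is flat, and its $(0,1)$-part defines a holomorphic bundle $\mathcal U_\eta$. Such pairs are closed under duals, tensor products, and passage to $D$-flat $\eta$-stable subbundles.

**Lemma 5.1.** *Every holomorphic section of $\mathcal U_\eta$ is killed by $D$ and by $\eta$, and so is $\nabla$-parallel. Every numerically flat bundle is isomorphic to some $\mathcal U_\eta$.*

*Proof.* By the Kähler identities, the $D$-closed $\mathcal U$-valued $(0,q)$-forms are exactly the harmonic ones. With differential $\eta\wedge$, they form a subcomplex of the Dolbeault complex of $\mathcal U_\eta$. The inclusion is a quasi-isomorphism, because it is one on the graded pieces of the filtration by Hodge theory. In degree zero this gives the first assertion.

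A numerically flat bundle is an iterated extension of hermitian flat bundles [DPS, Theorem 1.18]. By the quasi-isomorphism in degree one, an extension of a hermitian flat bundle $\mathcal U'$ by $\mathcal U_\eta$ is represented by a $D$-closed form $\beta$ with $\eta\wedge\beta=0$. So it is given by the pair $\big(\mathcal U\oplus\mathcal U',\left(\begin{smallmatrix}\eta&\beta\\0&0\end{smallmatrix}\right)\big)$. We conclude by induction. ∎

**Lemma 5.2.** *Let $\mathcal V=\mathcal U_\eta\subset T_W$ be a foliation. On the universal cover of $W$, the $\nabla$-parallel sections of $\mathcal V$ form a Lie algebra $\mathfrak h$ of complete holomorphic vector fields.*

*Proof.* The torsion $\nabla_uv-\nabla_vu-[u,v]$ is a holomorphic map $\Lambda^2\mathcal V\to\mathcal V$. It is parallel by Lemma 5.1. So the bracket of two parallel sections is parallel.

The adjoint $\eta^*$ is a holomorphic $1$-form with values in the hermitian flat bundle $\operatorname{End}\mathcal U$. Its restriction $\mathcal V\to\operatorname{End}\mathcal U$ is holomorphic, hence parallel. Thus for $v\in\mathfrak h$ the norm $|\eta(\bar v)|=|\eta^*(v)|$ is constant.

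Along a real integral curve $\sigma$ of $v$ we have $D_{\sigma'}v=-\eta(\bar v)v$. So $|v|$ grows at most exponentially in time. By compactness of $W$, the speed of $\sigma$ is $O(|v|)$, and $\sigma$ exists for all time. The same holds for $iv$, so $v$ is complete. ∎

**Lemma 5.3.** *Let $x$ be transcendental for a foliation $\mathcal V$, and let $M$ be a projective subvariety containing $x$. Let $\mathfrak k\subset\operatorname{Lie}\operatorname{Aut}^0(M)$ be a subalgebra of vector fields tangent to $\mathcal V$, on which evaluation at $x$ is injective. Then $\mathfrak k$ contains no nonzero algebraic subalgebra, and $\mathfrak k$ is abelian.*

*Proof.* A nonzero algebraic subalgebra would give a positive-dimensional algebraic orbit through $x$ tangent to $\mathcal V$. By Chevalley's theorem $[\mathfrak k,\mathfrak k]$ is algebraic: it is the Lie algebra of the derived group of the Zariski closure of $\langle\exp\mathfrak k\rangle$. Hence it is zero. ∎

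### 5.2 Proof of Theorem A(2)

Let $r\ge1$ be the rank of $\mathcal H$. Let $x\in Z$ be a transcendental point and $\Lambda$ the Zariski closure of its leaf.

*Step 0: resolution.* Local sections of $\mathcal H$ preserve the ideal of $\Lambda$. The point $x$ is smooth on $\Lambda$, since otherwise the whole leaf would lie in the singular locus. Vector fields lift to the normalization [Se] and then to its functorial resolution $W$ [GKK, Corollary 4.7].

The pull-back $\mathcal V$ of the bundle $\mathcal H$ therefore embeds in $T_W$. Its saturation is $\mathcal H_W$, for which $x$ is transcendental. We have $K_{\mathcal H_W}\equiv-B$, where $B\ge0$ is the divisor of $\det\mathcal V\to\det\mathcal H_W$. Lemma 3.1 gives $B=0$, so $\mathcal H_W=\mathcal V$.

We shall freely replace $W$ by connected finite étale covers and $x$ by a lift. The leaf through $x$ stays Zariski dense. Let $\nabla$ and $\mathfrak h$ be as in §5.1.

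*Step 1: the monodromy is virtually abelian.* Compose the flows of a basis of $\mathfrak h$, starting at $x$. This gives a holomorphic map $\mathbb C^r\to W$ whose image contains an open piece of the leaf. Precompose it with an entire curve that is dense in $\mathbb C^r$. We get a Zariski dense entire curve in $W$.

By Yamanoi [Ya], every linear representation of the fundamental group of such a manifold has virtually abelian image. After a cover, the monodromy group of $\nabla$ is abelian and torsion-free. The monodromy then factors through $\pi_1(\mathsf A)$, where $a\colon W\to\mathsf A$ is the Albanese map. This remains true on further covers. So $\mathfrak h$ acts by complete vector fields on the connected covering space
$$\widetilde W=W\times_{\mathsf A}\operatorname{Lie}\mathsf A.$$

*Step 2: the Albanese map.* The map $da\colon\mathcal V\to\operatorname{Lie}\mathsf A\otimes\mathcal O_W$ is parallel by Lemma 5.1. Write $\mathfrak a\otimes\mathcal O_W$ for its image, $\mathcal V_0$ for its kernel, and $\mathfrak h_0=\ker(\mathfrak h\to\mathfrak a)$. Then $[\mathfrak h,\mathfrak h]\subset\mathfrak h_0$, and the monodromy acts trivially on $\mathfrak h/\mathfrak h_0=\mathfrak a$.

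The leaf maps into $a(x)+\exp\mathfrak a$, and $a(W)$ generates $\mathsf A$. So $\exp\mathfrak a$ is Zariski dense in $\mathsf A$. The flows show that both $a(W)$ and the set of critical values of $a$ are invariant under $\exp\mathfrak a$. Hence $a$ is surjective and smooth. Its fibres are connected because $\pi_1(W)\to\pi_1(\mathsf A)$ is onto.

In particular, every finite étale cover of $W$ has irregularity at most $\dim W$. Replace $W$ by one of maximal irregularity, and let $M$ be the fibre through $x$. We claim that $b_1(M)=0$.

The period map of $R^1a_*\mathbb Z$ is a holomorphic map from $\operatorname{Lie}\mathsf A$ to a bounded domain, so it is constant. This local system therefore has finite monodromy, and becomes trivial after base change by an isogeny. By degeneration of the Leray spectral sequence, the resulting cover has first Betti number $b_1(\mathsf A)+b_1(M)$. Maximality proves the claim.

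*Step 3: $\mathfrak h_0$ is central and has finite monodromy.* Let $\mathcal L$ be sufficiently ample on $W$. For $s\in\operatorname{Lie}\mathsf A$, let $M_s$ be the fibre of $\widetilde W$ over $s$. Since $H^1(M_s,\mathcal O)=0$, the group $\operatorname{Aut}^0(M_s)$ is a closed subgroup of $\operatorname{PGL}(H^0(M_s,\mathcal L))$. Vertical vector fields thus act on $H^0(M_s,\mathcal L)$ by traceless endomorphisms, holomorphically in $s$. This gives a holomorphic map $\mathcal V_0\to a^*\operatorname{End}(a_*\mathcal L)$.

The coefficients of the characteristic polynomial are holomorphic sections of the bundles $\operatorname{Sym}^j\mathcal V_0^*$. They are parallel by Lemma 5.1. So for $u\in\mathfrak h_0$ the polynomial
$$\chi(T,u)=\det\big(T-u\mid H^0(M_s,\mathcal L)\big)$$
does not depend on $s$.

By Lemma 5.3 on $M$, the algebra $\mathfrak h_0$ is abelian. It also has no nonzero nilpotent element, since such an element spans an algebraic subalgebra. Hence $\chi(T,u)=\prod_i(T-\lambda_i(u))$, where the linear forms $\lambda_i$ span $\mathfrak h_0^*$. The monodromy preserves $\chi$, so it permutes the $\lambda_i$ and acts on $\mathfrak h_0$ through a finite group.

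For $v\in\mathfrak h$, the time-$t$ flow maps $M$ isomorphically onto another fibre. It preserves the restriction of $\mathcal L$, because $\operatorname{Pic}(M)$ is discrete, and it transforms $u$ into $e^{-t\operatorname{ad}v}u$. So the connected group $\{e^{t\operatorname{ad}v}\}$ also permutes the $\lambda_i$. It follows that $[\mathfrak h,\mathfrak h_0]=0$.

After base change by an isogeny of $\mathsf A$, we may assume $\mathcal V_0=\mathfrak h_0\otimes\mathcal O_W$. This gives the exact sequence in the theorem.

*Step 4: the group $G$.* Let $G$ be the Zariski closure of $\exp\mathfrak h_0$ in $\operatorname{Aut}^0(W)$. It is connected and commutative. It preserves each fibre of $a$, so it acts on $\widetilde W$.

The flows of $\mathfrak h$ induce algebraic isomorphisms between fibres and commute with $\exp\mathfrak h_0$. They therefore commute with $G$. An element of $G$ fixing one point of the leaf thus fixes the whole leaf, and is the identity. Consequently $G$ embeds in $\operatorname{Aut}^0(M)$, so it is linear. The set of points with trivial stabilizer is constructible and contains the leaf, so $G$ acts freely on a dense open subset of $W$.

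*Step 5: the group $Q$.* Send a general point of $W$ to the closure of its $G$-orbit. This defines a rational map $q$ from $W$ to the relative Hilbert scheme of $W/\mathsf A$. Let $\overline Q$ be the closure of its image.

The flows of $\mathfrak h$ map fibres to fibres, so they act holomorphically on the base change of the Hilbert scheme to $\operatorname{Lie}\mathsf A$. They commute with $G$, so $q$ is equivariant. Hence they preserve both the domain of $q$ and $\overline Q\times_{\mathsf A}\operatorname{Lie}\mathsf A$. In particular $q$ is defined at $x$, since the leaf is Zariski dense.

The ideal $\mathfrak h_0$ acts trivially on $\overline Q\times_{\mathsf A}\operatorname{Lie}\mathsf A$, and deck transformations act trivially on $\mathfrak h/\mathfrak h_0$. So the action descends to an action of $\mathfrak a$ on $\overline Q$ by commuting vector fields. It is faithful because it lifts the action on $\mathsf A$.

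Let $Q$ be the Zariski closure of $\exp\mathfrak a$ in $\operatorname{Aut}^0(\overline Q)$. It is connected and commutative. The orbit $Q\cdot q(x)$ contains the image of the leaf, so it is dense, and hence free by commutativity. We identify $Q$ with this open orbit.

Let $W^\circ$ be the set of points $w$ at which $q$ is defined, $q(w)\in Q$, and $\dim G\cdot w=\dim G$. It is open and dense, and it is preserved by $G$ and by the flows. Every $w\in W^\circ$ lies on the subscheme $q(w)$. So a general fibre of $W^\circ\to Q$ is a single free $G$-orbit, along which $q$ is smooth.

The set of points of $Q$ over which this fails is invariant under $\exp\mathfrak a$ and is not Zariski dense. It is therefore empty. Thus $W^\circ\to Q$ is smooth and surjective. The map $G\times W^\circ\to W^\circ\times_QW^\circ$ is a bijective morphism of smooth varieties, hence an isomorphism. So $W^\circ\to Q$ is a principal $G$-bundle. Finally, $\mathcal V$ is $G$-invariant because $G$ commutes with $\mathfrak h$. ∎

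## 6. Consequences and an example

**Proof of Corollary C.** (1) If $\mathcal H=0$, then $Z$ is a curve. Otherwise a very general leaf is Zariski dense in $Z$. A resolution of a klt variety has the same fundamental group as the variety [Ta]. So after an étale cover of $Z$ we may assume that $W$ is a resolution of $Z$. We have
$$1=(\dim G-\dim\mathfrak h_0)+(\dim Q-\dim\mathfrak a).$$

We claim that $\mathcal H_W$ is trivial. This is clear if $\mathfrak h_0=0$. Otherwise $\dim G>\dim\mathfrak h_0$ by Lemma 5.3, so $\mathfrak a=\operatorname{Lie}Q$. Then $Q\to\mathsf A$ is an isogeny, and it is an isomorphism because $a$ has irreducible fibres.

The extension in Theorem A(2) is pulled back from $\mathsf A$, where it has a class $e\in H^1(\mathsf A,\Omega^1)\otimes\mathfrak h_0$. The image of $e$ in $H^1(\mathsf A,\Omega^1)\otimes\operatorname{Lie}G$ is the Atiyah class of $W^\circ\to\mathsf A$. Write $G=\mathbb G_m^s\times\mathbb G_a^t$. The first $s$ components of the Atiyah class are first Chern classes. The others vanish, since $d\colon H^1(\mathcal O)\to H^1(\Omega^1)$ is zero. So the image of $e\colon H^1(\Omega^1)^*\to\mathfrak h_0$ is the Lie algebra of a subtorus. Lemma 5.3 gives $e=0$, which proves the claim.

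Hence $\mathcal H$ is trivial on $Z$, and $H^0(Z,\mathcal H)$ is abelian by Lemma 5.3. The Zariski closure of the group it generates is commutative and acts faithfully on $Z$ with a dense orbit. This is $(*)$.

(2) The cover is étale by purity, and $\mathcal H$ is regular and numerically flat. Such a foliation is hermitian flat by [DPPT, Theorem 1.1].

(3) Here $X$ is simply connected, so $X=Y\times Z$. The factor $Y$ is a point, being rationally connected with $K_Y\sim0$. Thus $\mathcal F=\mathcal H$ is flat by Lemma 5.1, hence trivial. Its sections commute by Lemma 5.3. ∎

**Example 6.1.** Let $E$ be an elliptic curve and $\mathsf A=E\times E$. Integer symmetric $2\times2$ matrices define classes in $\operatorname{NS}(\mathsf A)$. Let $L_1$ and $L_2$ be line bundles with classes $\left(\begin{smallmatrix}1&0\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$. The constant vector field $v=(1,\sqrt2-1)$ is an eigenvector of the second matrix with eigenvalue $\sqrt2$. Hence
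$$\iota_vc_1(L_2)=\sqrt2\,\iota_vc_1(L_1)\ne0\quad\text{in }H^1(\mathsf A,\mathcal O).$$

Let $W^\circ\to\mathsf A$ be the $\mathbb G_m^2$-bundle defined by $(L_1,L_2)$, and let $u=(1,\sqrt2)\in\operatorname{Lie}\mathbb G_m^2$. By the displayed identity, the Atiyah bundle of $W^\circ$ contains a non-split extension of $\mathcal O\cdot v$ by $\mathcal O\cdot u$. Pull this extension back to the fourfold
$$W=\mathbb P(\mathcal O\oplus L_1)\times_{\mathsf A}\mathbb P(\mathcal O\oplus L_2).$$
The result is a subsheaf $\mathcal H\subset T_W$. It is a subbundle outside the zeros of $u$, which have codimension two. It is involutive because $u$ commutes with invariant vector fields. So $\mathcal H$ is a codimension two foliation with $K_{\mathcal H}\sim0$.

The vectors $v$ and $u$ generate Zariski dense subgroups of $\mathsf A$ and $\mathbb G_m^2$. Hence the leaves in $W^\circ$ are Zariski dense and contain no algebraic curve. In particular $\mathcal H$ is not uniruled, so it is canonical by [D1, Proposition 4.22].

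Pull-back on $H^1(\mathcal O)$ is injective under surjective morphisms of projective manifolds. So the extension stays non-split, and the bundle $\mathcal H$ stays nontrivial, on every generically finite cover.
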